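# Chevalley's theorem over $\mathbb F_2$ and the second Hamiltonian cycle in odd-degree graphs are PPA-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Any $m$ quadratic forms in $2m+1$ variables over $\mathbb F_2$ have a nontrivial common zero. A Hamiltonian graph with all degrees odd has a second Hamiltonian cycle. We prove that finding either object is PPA-complete, the second even when every degree is 3 or 5. Papadimitriou placed both problems in PPA in 1994, and their completeness has been open since.

## 1. Introduction

De Loera, Hillar, Malkin and Omar [9] start from Alon's question [1] of whether proofs by the polynomial method can be turned into efficient algorithms. They also record as open the complexity of finding a second Hamiltonian cycle that is known to exist. The basic cases of these questions are two total search problems.

- **Chevalley$_2$.** We are given polynomials over $\mathbb F_2$, written as sums of monomials, whose degrees sum to less than the number of variables. Given one common zero, find another. It exists by the Chevalley–Warning theorem.
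- **Smith.** Given a graph with all degrees odd and a Hamiltonian cycle, find another. It exists by Smith's theorem [15] for cubic graphs and by Thomason's theorem [14] in general.

Papadimitriou [13] proved that both lie in PPA, the class of search problems whose totality follows from the parity argument. We use the following standard PPA-complete problem [2].

- **Lonely.** Given a circuit computing an involution $f$ of $\{0,1\}^n$ with $f(0)=0$, find a nonzero element of $\operatorname{Fix}(f)=\{x:f(x)=x\}$.

The conditions on $f$ can be enforced syntactically. From any circuit $C$, put $f(x)=C(x)$ if $C(C(x))=x$ and $x,C(x)\ne0$, and put $f(x)=x$ otherwise.

### Previous results

Belovs, Ivanyos, Qiao, Santha and Yang [3] proved PPA-completeness for variants of Chevalley's theorem and the Combinatorial Nullstellensatz in which the input is an arithmetic circuit of a special form. Göös, Kamath, Sotiraki and Zampetakis [11] proved completeness for an explicit variant in which the degree condition is relaxed and a symmetry is supplied. They considered it unlikely that the original problem is complete [11, §1.2.3]. Björklund [5] recently proved that a promise version of the Combinatorial Nullstellensatz for arithmetic circuits is NP-hard under randomized reductions.

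For Smith, Thomason's algorithm can take exponential time [12, 7]. Exponential-time algorithms for cubic graphs are given in [8], and bipartite Pfaffian graphs of minimum degree three admit a linear-time algorithm [6]. Completeness is noted as open in [10]. I know of no earlier proof of even PPAD-hardness for either Chevalley$_2$ or Smith.

### New results

All bijections below are computable in polynomial time in both directions.

**Theorem 1.** From an instance $f$ of Lonely one can construct in polynomial time $m$ quadratic forms in $2m+1$ variables over $\mathbb F_2$ whose common zeros are in bijection with $\operatorname{Fix}(f)$, with $0$ corresponding to $0$. Hence Chevalley$_2$ is PPA-complete, already for quadratic forms.

**Theorem 2.** From an instance $f$ of Lonely one can construct in polynomial time a simple graph with all degrees in $\{3,5\}$ whose Hamiltonian cycles are in bijection with $\operatorname{Fix}(f)\times\operatorname{Fix}(f)$. Hence Smith is PPA-complete, already for these degrees.

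The degree in Theorem 1 is the least possible, since linear systems are solved by elimination. The theorem also bears directly on Alon's question. For quadratic forms $Q_1,\dots,Q_m$ in $\xi_1,\dots,\xi_{2m+1}$, the polynomial
$$\prod_i(1+Q_i)+\prod_j(1+\xi_j)$$
visibly satisfies the hypothesis of the Combinatorial Nullstellensatz. Its nonroots are the nontrivial common zeros of the $Q_i$. An efficient algorithm for this one application would therefore solve every problem in PPA.

Two cases are not settled here: Smith restricted to cubic graphs (for which some authors reserve the name), and Chevalley's problem in odd characteristic.

### Outline

Section 2 converts $f$ into a bipartite assignment problem with local rules, in which one side has exactly one more vertex than the other. This surplus of one becomes the slack in Chevalley's inequality (Section 3) and the free end of a Hamiltonian path (Section 4). The schedule in Section 2 follows Bennett's method of computing and uncomputing [4]. Section 4 uses the path rotations of Thomason's argument [14].

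## 2. A switching network

### 2.1 Cells and events

Order $\{0,1\}^n$ lexicographically. For $x\in\{0,1\}^n$ and $y=(y_0,y')\in\{0,1\}\times\{0,1\}^n$, let
$$\mathrm{Enc}(x)=\big([x>f(x)],\ \min(x,f(x))\big),\qquad \mathrm{Test}(y)=[y'<f(y')].$$
Let $\mathrm{Dec}(y)$ be $y'$ if $y_0=0$ and $f(y')$ otherwise. Since $f$ is an involution,
$$\mathrm{Test}(\mathrm{Enc}(x))=0\iff f(x)=x, \tag{1}$$
$$\text{if }\mathrm{Test}(y)=1,\text{ then }\quad y=\mathrm{Enc}(x)\iff x=\mathrm{Dec}(y). \tag{2}$$

The *cells* are the *registers* $x_1,\dots,x_n,y_0,\dots,y_n$ and the gates of three separate circuits for Enc, Test and Dec. We arrange the following.

- Every gate is the OR of two literals.
- Test does not read $y_0$. Its output gate is called $\tau$.
- Each register $r$ has its own output gate $o(r)$. It lies in Enc if $r=y_j$ and in Dec if $r=x_i$.
- The output gates are exactly the gates read by no other gate.

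The *schedule* is the following sequence of *events*, numbered $1,\dots,L$. The gates of a circuit are born one at a time in topological order and die in the reverse order. The registers $x_2,\dots,x_n$ are alive from the outset.

> Birth of $x_1$; births of the gates of Enc; births of $y_0,\dots,y_n$; births of the gates of Test; births of the gates of Dec; the *midpoint*; deaths of the gates of Enc; deaths of $x_1,\dots,x_n$; deaths of the gates of Dec; death of $y_0$.

Every cell has one or two events. During an event, each cell other than the cell of that event is *unborn*, *alive* or *dead*. The schedule has the following property.

**(S)** During each event, the inputs of every alive gate are alive. So are the inputs of the cell of the event, if it is a gate. In particular, no alive gate reads the cell of the event.

### 2.2 The network

The network is a bipartite multigraph on *plugs* and *sockets*. A plug has two or three *ports*. Each port is either an edge to a socket or is *dangling*. A plug with three ports is a *switch*. Its ports are numbered $0,1,2$, and port 2 is its *stem*.

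**Sockets of events.** Each cell $c$ has a socket $D_c$. It has a socket $I_c$ if it has a birth other than event 1, and a socket $O_c$ if it has a death other than event $L$. There is one further socket $Z$. The *left* and *right* sockets of an event, where they exist, are $(I_c,D_c)$ for the birth of $c$, $(D_c,O_c)$ for its death, and $(Z,Z)$ for the midpoint.

**The clock.** For $1\le t<L$, a plug $q_t$ has a *left* edge to the right socket of event $t$ and a *right* edge to the left socket of event $t+1$. If $c$ is born at event $t$, then $q_tD_c$ is its *start edge*. If it dies at event $t'$, then $q_{t'-1}D_c$ is its *end edge*.

**Switches.** Each cell $c$ has an *inner* socket $N_c$ and a switch $\pi_c$ whose ports $0,1,2$ lead to $O_c,I_c,N_c$. A port dangles if its socket does not exist. The other switches of $c$ have edges to $D_c$, called *leaves*, each with a value 0 or 1.

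- A register $c$ has a switch $\rho_c$. Its stem leads to $N_c$, and its port $b\in\{0,1\}$ is a leaf of value $b$.
- A gate $c$ has a second inner socket $N'_c$ and switches $\alpha_c,\alpha'_c$, whose stems lead to $N_c,N'_c$ respectively. Their ports $0,1$ stand for the values of the first and second input cell respectively. At each switch, the port that makes the literal true is a leaf of value 1. The other port of $\alpha_c$ leads to $N'_c$. The other port of $\alpha'_c$ is a leaf of value 0, except that it dangles when $c=\tau$.

A cell has as many switches as it has sockets among $D_c,N_c,N'_c$. There are $L-2$ other sockets and $L-1$ clock plugs. Thus
$$\#\text{plugs}=\#\text{sockets}+1. \tag{3}$$

**Rules.** Each switch has a *control set* of edges at some socket $D_a$, and we say it is *controlled from* $D_a$. Let $\Phi_a$ be the set of leaves of $a$ of value 1.

- The control set of $\pi_c$ consists of the start edge of $c$. It is an empty set at $D_c$ if there is no start edge.
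- The control set of $\alpha_c$ or $\alpha'_c$ is $\Phi_a$, where $a$ is the corresponding input cell.
- The control set of $\rho_r$ is $\Phi_{o(r)}$.

The *control bit* $b$ of a switch is 1 if an edge of its control set is used, and 0 otherwise. Port $1-b$ is then *closed*, with one exception. The *release edge* of $x_i$ is the start edge of $o(x_i)$, and that of $y_j$ is the end edge of $o(y_j)$. When the release edge of $r$ is used, $\rho_r$ is *released*, and its stem is closed instead.

A *configuration* is a choice of one port for each plug such that every socket is used. By (3), either one socket is used twice (it is *double*) or one dangling port is chosen, but not both. All other sockets are *single*. A configuration is *legal* if no switch controlled from a single socket uses its closed port. Nothing is required of switches controlled from the double socket.

### 2.3 Legal configurations

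List the switches of a cell as $\pi_c,\rho_c$ or as $\pi_c,\alpha_c,\alpha'_c$. Consecutive switches share an inner socket. This gives:

**(T)** If the inner sockets of $c$ are single, exactly one switch of $c$ does not use an inner socket. Each earlier switch uses the inner socket it shares with its successor, and each later switch uses its stem.

Call a cell *quiet* if its sockets are single and its switches use no dangling port. In a legal configuration, (T) and the rule for $\pi_c$ leave three possibilities for a quiet cell.

| Status | The exceptional switch uses | $D_c$ carries | Clock plugs beside the birth point | Clock plugs beside the death point |
|---|---|---|---|---|
| unborn | $I_c$ | the start edge | left | left |
| alive | a leaf | that leaf | right | left |
| dead | $O_c$ | the end edge | right | right |

The last two columns follow because $I_c,D_c,O_c$ are single. They apply to those clock plugs that exist. The *value* of an alive cell is the value of its leaf.

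**Lemma 3.** In every legal configuration there is an event $t$ such that $q_i$ points right for $i<t$ and left for $i\ge t$. All cells other than the cell $c$ of this event are quiet and have their scheduled status. Moreover:

(a) A double socket is $Z$ or a socket of $c$. If it is $I_c$, then $D_c$ carries the start edge. If it is $O_c$, then $D_c$ carries the end edge. If it is $D_c$, then it carries one leaf and one clock edge.

(b) Suppose $D_c$ is double. Then every switch controlled from $D_c$ uses its stem, with one exception. If $c=o(r)$ and the release edge of $r$ is used, then $\rho_r$ uses port $b$, where $b$ is the value of the leaf used at $D_c$.

(c) The legal configurations that use a dangling port are in bijection with $\operatorname{Fix}(f)$.

*Proof.* At most one cell is not quiet. If all are quiet, then $Z$ is double, and the table gives the first two assertions with $t$ the midpoint.

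Otherwise let $c$ be the cell that is not quiet. The two clock plugs beside any event not belonging to $c$ point the same way. If $c\ne x_1$, then $x_1$ is not unborn, because $I_{x_1}$ does not exist. So $q_1$ points right. Similarly, $q_{L-1}$ points left if $c\ne y_0$. Hence all clock plugs before the first event of $c$ point right, all after its last event point left, and all between its two events agree. This gives $t$, and the table gives the statuses.

By (S) and the rules, every alive gate has the value computed from its inputs. An alive register $r$ has the value of $o(r)$ whenever $o(r)$ is alive.

(a) The sockets $I_c$ and $O_c$, where they exist, each carry a clock edge. The socket $D_c$ carries exactly one clock edge: the start edge if $t$ is a birth, and the end edge if $t$ is a death. If $I_c$ or $O_c$ is double, then $\pi_c$ uses it and the rule for $\pi_c$ applies. This proves (a).

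(b) A leaf of $c$ is used, so $\pi_c$ uses its stem. A gate that reads $c$ is not alive, so by (T) its switches $\alpha,\alpha'$ use their stems.

It remains to consider $\rho_r$ when $c=o(r)$. If the release edge is unused, then $t$ is the birth of $o(y_j)$ or the death of $o(x_i)$. The register is then unborn or dead, so $\rho_r$ uses its stem.

If $t$ is the birth of $o(x_i)$, all registers and all gates of Enc and Test are alive. Their values satisfy $y=\mathrm{Enc}(x)$. They also satisfy $\mathrm{Test}(y)=1$, since $\tau$ has only leaves of value 1. By (2), $x=\mathrm{Dec}(y)$. The switches $\alpha_c,\alpha'_c$ obey their rules, so the leaf used at $D_c$ has value $\mathrm{Dec}(y)_i=x_i$.

If $t$ is the death of $o(y_j)$, all registers and all gates of Dec and Test are alive. Then $x=\mathrm{Dec}(y)$ and $\mathrm{Test}(y)=1$. By (2), the leaf has value $\mathrm{Enc}(x)_j=y_j$.

(c) Now no socket is double, so all rules hold. If $\pi_c$ used a dangling port, its rule would force $t=1$ or $t=L$. Then $c$ would be a register, and $\rho_c$ would be released. By (T) it would use its stem, which is closed.

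So the dangling port is that of $\alpha'_\tau$, and $t$ is the birth of $\tau$. The values $x$ of the first $n$ registers determine all other values, and hence the configuration. The rules at $\tau$ say that $\mathrm{Test}(\mathrm{Enc}(x))=0$. Conversely, every such $x$ gives a legal configuration, since all $\rho_{x_i}$ are released at this event. Apply (1). ∎

## 3. Quadratic equations: proof of Theorem 1

We first give each switch a controlling socket of its own. For each edge $e$ at that socket, we specify a port $\kappa(e)$ of the switch that $e$ closes.

Let $\Phi$ be a control set at $D_c$, and suppose it controls switches $\sigma_1,\dots,\sigma_k$ of types $\pi,\alpha,\alpha'$. Add a *chain* of sockets $d_1,\dots,d_k$ and plugs $p_1,\dots,p_k$. The plug $p_i$ has edges to $d_i$ and $d_{i+1}$, where $d_{k+1}=D_c$. Redirect the edges of $\Phi$ to $d_1$. The socket $d_i$ controls $\sigma_i$: the edge $p_id_i$ closes port 1, and every other edge at $d_i$ closes port 0.

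The switch $\rho_r$ remains controlled by $D_{o(r)}$. No gate reads $o(r)$, so the only chain there belongs to the start edge. We treat the last edge of that chain as the start edge. The release edge closes the stem of $\rho_r$, leaves of value 1 close port 0, and the remaining edges close port 1.

The extended network still satisfies (3). Take a variable $\xi_e$ over $\mathbb F_2$ for each port $e$, including dangling ports. Impose
$$\sum_{e\text{ at }v}\xi_e=1\qquad\text{for each plug and each non-controlling socket }v, \tag{4}$$
$$\sum_{e\text{ at }d}\xi_e\,(1+\xi_{\kappa(e)})=1\qquad\text{for each controlling socket }d. \tag{5}$$

**Lemma 4.** The solutions of (4) and (5) are in bijection with the legal configurations that use a dangling port.

*Proof.* Given a solution, say that $e$ is used if $\xi_e=1$. By (4), every plug uses one or three ports. If a switch used all three, every term of its equation (5) would vanish. So every plug uses exactly one port. Both (4) and (5) force their socket to be used. We therefore have a configuration $\Gamma'$ of the extended network.

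Consider a chain. Let $j$ be the number of used edges of $\Phi$. Let $\varepsilon$ be 1 if $p_k$ uses $D_c$, and 0 otherwise. The $k$ sockets of the chain receive $j+k-\varepsilon$ edges, so $j\ge\varepsilon$. Deleting the chains and restoring the edges of $\Phi$ thus gives a configuration $\Gamma$ of the original network.

The socket $D_c$ is single in $\Gamma$ exactly when it and all its chain sockets are single in $\Gamma'$. In that case $j=\varepsilon$ and each $p_i$ uses $d_{i+j}$. Equations (5) at these sockets then say precisely that the switches controlled from $D_c$ avoid their closed ports. Hence $\Gamma$ is legal.

Suppose a socket $d$ is double in $\Gamma'$. If it is non-controlling, (4) reads $1+1=1$, which is false. If it controls $\sigma$, then in $\Gamma$ the switch $\sigma$ is controlled from a double socket. By Lemma 3(b), neither used edge at $d$ closes the port used by $\sigma$. So (5) also reads $1+1=1$. Hence no socket is double, and $\Gamma$ uses a dangling port.

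Conversely, a legal configuration with a dangling port extends uniquely over the chains, and the extension satisfies (4) and (5). ∎

Let the extended network have $a$ plugs, of which $m$ are switches. There are $2a+m$ variables, $m$ equations of type (5), and $2a-1-m$ equations of type (4).

The left sides of (4) are linearly independent. Indeed, a dependency is a set of vertices that contains both or neither end of every edge. The network is connected and the controlling sockets are excluded, so this set is empty.

Let $\xi^0$ be the solution corresponding to $0\in\operatorname{Fix}(f)$. Equations (4) define an affine space through $\xi^0$ of dimension
$$(2a+m)-(2a-1-m)=2m+1.$$
Choose coordinates on it with origin $\xi^0$. Equations (5) become the vanishing of $m$ polynomials of degree at most two without constant terms. Replacing each linear monomial by its square turns them into quadratic forms with the same values over $\mathbb F_2$. Lemmas 3(c) and 4 complete the proof of Theorem 1. ∎

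## 4. Hamiltonian cycles: proof of Theorem 2

### 4.1 Reduction to paths with forced edges

Consider a graph with a vertex $s$ of degree 1 and a matching of *forced* edges, written $u\sim v$. A *thread* is a Hamiltonian path that starts at $s$ and contains every forced edge. Its last vertex is its *head*.

A *rotation* adds an unused edge from the head to a vertex, the *pivot*, and deletes the edge from the pivot to its successor. The result is another Hamiltonian path from $s$. The rotation is *safe* if the deleted edge is unforced. This holds whenever the pivot has no forced edge, or the thread enters the pivot by its forced edge.

**Proposition 5.** From $f$ one can construct in polynomial time such a graph $G$, simple and of maximum degree at most 5, with these properties:

1. Every rotation of every thread is safe.
2. The threads whose head has even degree are in bijection with $\operatorname{Fix}(f)$.

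*Proof of Theorem 2 from Proposition 5.* Subdivide each forced edge once. No Hamiltonian path from $s$ ends at a subdividing vertex. Otherwise we could rotate along the unused edge at that vertex. Since forced edges form a matching, this would give a thread, and the inverse rotation would be unsafe. So the Hamiltonian paths from $s$ that end at a vertex of even degree are in bijection with $\operatorname{Fix}(f)$.

We preserve this property while removing vertices of even degree. First make their number odd, if necessary by attaching a new pendant starting vertex to $s$.

Given three such vertices $v_1,v_2,v_3$, add a new starting vertex $s'$ and a vertex $z$ adjacent to $s',s,v_1,v_2,v_3$. A Hamiltonian path from $s'$ consists of $s',z$ followed by an old Hamiltonian path. The old path either starts at $s$, or runs from some $v_i$ to $s$. Now the $v_i$ have odd degree and $s$ has degree 2. So the bijection is preserved: old paths ending at a $v_i$ are reversed, and the others are kept. The number of vertices of even degree drops by two, and the maximum degree stays at most 5.

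Repeat until only one vertex $v$ has even degree, and again call the starting vertex $s$. Take a second copy of the graph, with vertices $\tilde s,\tilde v$, and add the edges $v\tilde s$, $\tilde vs$ and $s\tilde s$. All degrees are now 3 or 5. Since $\{s,\tilde s\}$ is a vertex cut, no Hamiltonian cycle uses $s\tilde s$. The Hamiltonian cycles therefore correspond to pairs of Hamiltonian $s$–$v$ paths, one in each copy. The given cycle is the one for $(0,0)$, and any other reveals a nonzero fixed point. ∎

We build $G$ in three stages. Paths are written as sequences of vertices, and a bar denotes reversal.

### 4.2 Adding forced edges to the network

The edges of the network of Section 2 are unforced, and dangling ports contribute no edge. Add a vertex $s$ and the following forced edges.

- For a register $c$, add $\pi_c\sim\rho_c$. For a gate $c$, add $\pi_c\sim N'_c$ and $\alpha_c\sim\alpha'_c$.
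- If $c$ is born at event $t>1$, add $I_c\sim q_t$. If it dies at event $t'<L$, add $q_{t'-1}\sim O_c$. Also add $q_1\sim q_{L-1}$.
- List the cells as $c_1,c_2,\dots$, with $\tau$ last. Add $s\sim D_{c_1}$, all $N_{c_i}\sim D_{c_{i+1}}$, and $N_\tau\sim Z$.

Every vertex now has exactly one forced edge.

Suppose the switches of $c$ other than $\sigma$ are matched to its inner sockets. With the forced edges, this gives a path $T$ from $N_c$ to $\sigma$. Omitting subscripts, $T$ is one of
$$N\rho\,\pi,\qquad N\pi\rho,\qquad N\alpha\,\alpha'N'\pi,\qquad N\pi N'\alpha'\alpha,\qquad N\pi N'\alpha\,\alpha'. \tag{6}$$
A quiet cell therefore gives a path from $D_c$ to $N_c$. According as the cell is unborn, alive or dead, this path is
$$D_c\,q_t\,I_c\,\overline T,\qquad D_c\,\overline T,\qquad D_c\,q_{t'-1}\,O_c\,\overline T. \tag{7}$$

### 4.3 Drivers

The gadget that will replace $\rho_r$ reads its release status from a single edge. That edge can be added safely from only one end, and which end depends on the control bit. A *driver* arranges this.

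For each register $r$, delete its release edge $qD$, where $D=D_{o(r)}$. Add the following.

- Sockets $A,B,C,U,V,M$, plugs $a,h$, switches $\lambda,\mu$, and three *triangle vertices* $v,v',w$.
- Forced edges $a\sim B$, $C\sim U$, $h\sim V$ and $\lambda\sim\mu$.
- Unforced edges $qV,\ hD,\ hU,\ aA,\ aC,\ Bv,\ Bv',\ vv',\ vw,\ v'w,\ wC$.
- Ports $0,1,2$ of $\lambda$ leading to $V,U,M$. The control set of $\lambda$ is $\{v'B\}$.
- Ports $0,1,2$ of $\mu$ leading to $B,A,M$. The control set of $\mu$ is $\Phi_{o(r)}$.

Insert the drivers in series into the forced edge at $s$, each with first vertex $A$ and last vertex $M$, using forced edges between them. If $qD$ belonged to a control set, $hD$ takes its place. Put $g_r=v'w$, and now declare $\rho_r$ released exactly when $g_r$ is *unused*. Call the resulting graph $G_1$.

A *pattern* is a spanning subgraph $P$ of $G_1$ with these properties:

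- It contains all forced edges and no triangle $vv'w$.
- It has degree 1 at $s$ and at one other vertex, its *head*, which is not a socket.
- It has degree 2 elsewhere.

A pattern need not be connected. A *move* is a pair $(P,e)$, where $e$ is an unused edge or a dangling port at the head. The *position* of a switch is its port in $P$, or $e$ if the switch is the head. Control bits and release statuses are read in $P$.

A switch is *exempt* if $e$ lies in its control set, or if it is $\rho_r$ and $e=g_r$. A move is *legal* if no non-exempt switch is at its closed port. A switch is *idle* if it is unreleased and at its stem, or released and at port 0 or 1. Switches other than the $\rho_r$ are never released.

**Lemma 6.** Let $(P,e)$ be a legal move.

(a) If $e$ lies in a control set $\Phi$, then $P$ contains no edge of $\Phi$, and every switch with control set $\Phi$ is idle.

(b) If $e=g_r$, then $\rho_r$ is at port $b$, where $b$ is its control bit. The head is $v'$ if $b=0$ and $w$ if $b=1$.

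(c) If $P$ is a thread and $e$ is an edge, the rotation along $e$ is safe.

(d) The legal moves with $e$ dangling are in bijection with $\operatorname{Fix}(f)$, and in each of them $P$ is a thread.

*Proof.* **States of a driver.** At most two edges of $P$ leave its triangle. By parity and the definition of a pattern, exactly one leaves if the head is in the triangle, and exactly two leave otherwise. Each of the six sockets has one unforced edge in $P$. Counting these edges gives
$$[qV\in P]=[hD\in P]+[\text{the head is in the driver}].$$

Suppose first that the head is outside the driver or equals $h$. The triangle covers $B$ and $C$, so $a$ uses $A$ and $\mu$ uses $M$. The switch $\lambda$ is not exempt, and its rule leaves two *rest states*:
$$\begin{aligned}
&A\,a\,B\,v\,v'w\,C\,U\,h\,V\lambda\,\mu\,M &&\text{if }qV\notin P,\\
&A\,a\,B\,v'v\,w\,C\,U\,\lambda\,\mu\,M\quad\text{and}\quad q\,V h &&\text{if }qV\in P.
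\end{aligned}$$
In a rest state, $\rho_r$ is released exactly when $qV\in P$.

Suppose next that the head is any other vertex of the driver. Then $qV$ and $hU$ are used, so $\lambda$ is the head or uses $M$. The ways to cover $A,B,C$ give the following list. Here $\Delta$ is $vv'w$ or $v'vw$, and
$$Y=C\,U\,h\,V\,S\,M\,\lambda\,\mu.$$
The symbol $S$ stands for the part outside the driver, attached by $Vq$ and by the forced edge at $M$.

| Head | State |
|---|---|
| $\lambda$ | $A\,a\,B\,\Delta\,C\,U\,h\,V\,S\,M\,\mu\,\lambda$ |
| $\mu$ | $A\,a\,B\,\Delta\,Y$ |
| $a$ | $A\,\overline Y\,\overline\Delta\,B\,a$ |
| in the triangle, with $\mu$ at port 0 | $A\,a\,B\,\overline Y$ followed by $wv'v$ or $wvv'$ |
| in the triangle, with $\mu$ at port 1 | $A\,\overline Y\,a\,B$ followed by $vv'w$, $vwv'$, $v'wv$ or $v'vw$ |

In general these sequences only specify the edges used at the driver. If $P$ is a thread, then $S$ is a path and the sequence is the final part of $P$.

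**The associated configuration.** Give each plug of the original network its port in $P+e$, reading $qV$ as the release edge. This is a configuration $\Gamma$. If the head lies in the driver of $r$, or if $e$ is that driver's edge $qV$, then $D_{o(r)}$ is double. Otherwise $e$ dangles or ends at the double socket.

Consequently, a network switch controlled from a single socket is not exempt, and it has the same control bit and release status in $P$ as in $\Gamma$. So $\Gamma$ is legal.

(a) If $e=v'B$, the table shows that $\lambda$ is at its stem. Otherwise $\Phi$ lies at the double socket of $\Gamma$, and we apply Lemma 3(a) and (b). When $e$ is a leaf, all drivers are at rest. So every $\mu$ is at its stem, and the release statuses in $P$ and $\Gamma$ agree.

(b) By Lemma 3, $D_{o(r)}$ carries the release edge and a leaf of some value $b$, and $\rho_r$ is at port $b$. This leaf belongs to $P$, so $b$ is the control bit of both $\rho_r$ and $\mu$. The switch $\mu$ is not exempt, so it too is at port $b$. In the last two rows of the table, $g_r$ is an unused edge at the head only for the endings $wvv'$ and $v'vw$ respectively.

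(c) Triangle vertices have no forced edges. In each row of the table, every socket joined to the head by an unforced edge is entered by its forced edge. The same holds in the rest states for $e=qV$ and $e=hU$.

Otherwise the pivot is the double socket $d$ of $\Gamma$, and all drivers are at rest. The thread passes through the drivers and then through the quiet cells in order, as in (7), with $V,h$ inserted in any used release edge. If $d=Z$, it enters $d$ by its forced edge.

If $d$ belongs to a cell $c$, the thread enters $D_c$ by its forced edge. If $d$ is $I_c$ or $O_c$, Lemma 3(a) shows that it continues along the start or end edge, and then along the forced edge to $d$. If $d$ is an inner socket, the thread ends with one of the paths (6). There, each inner socket joined to the head by an unforced edge is entered by its forced edge.

(d) All drivers are at rest, so $(P,e)\mapsto\Gamma$ is a bijection onto the configurations of Lemma 3(c). Let $t$ be the birth of $\tau$. Starting at $s$, the pattern passes through all drivers and all cells other than $\tau$. It then continues
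$$D_\tau\ q_t\ I_\tau\ q_{t-1}\cdots q_1\ q_{L-1}\cdots Z\ T.$$
The first omitted part alternates between clock plugs and the sockets $I$ of earlier births. The second alternates between the sockets $O$ and the clock plugs after the midpoint. The remaining clock plugs and sockets $I$ lie on the paths (7) of unborn cells. So $P$ is a thread. ∎

### 4.4 Replacing switches by gadgets

Replace every switch $\sigma$ of $G_1$ by the following gadget.

**Selector.** Take sockets $Q_0,Q_1,Q_2,J$ and plugs $p_j,t_j$ for $j=0,1,2$. Add the unforced edges $p_jQ_j$, $t_jQ_j$ and $t_jJ$. The plug $p_j$ inherits the edge at port $j$ of $\sigma$, if there is one. Add $p_2\sim Q_1$ and $p_1\sim Q_0$, and let $p_0$ inherit the forced edge of $\sigma$. The socket $J$ has no forced edge.

**Control part.** Take sockets $E,F,F'$ and plugs $u_0,u_1,k$. Add $t_2\sim F$, $k\sim E$, and the unforced path
$$E\ u_0\ F'\ u_1\ F\ k. \tag{8}$$

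**Release part.** If $\sigma$ is not a register switch, just add $t_0\sim u_0$ and $t_1\sim u_1$. If $\sigma=\rho_r$, replace the edge $g_r$ by an unforced path with six new vertices, the *release track*
$$w\ \ell\ z_1\ z_3\ z_4\ z_2\ \ell'\ v'. \tag{9}$$
Then add $t_0\sim z_1$, $t_1\sim z_2$, $z_3\sim u_0$, $z_4\sim u_1$ and $\ell\sim\ell'$.

For each control set $\Phi$, join the paths (8) of its switches in series, by an unforced edge from each $k$ to the next $E$. Redirect the edges of $\Phi$ to the first $E$, and join the last $k$ to the socket of $\Phi$. This is the *control track* of $\Phi$.

Finally, insert the gadgets in series into the forced edge at $s$, ahead of the drivers. Each has first vertex $Q_2$ and last vertex $F'$, and the connecting edges are forced. This is the graph $G$.

It is simple, and its forced edges form a matching. Each $D_c$ has its forced edge, at most one edge for each of start and end, and at most two edges for leaves. Here we use that, for a gate other than $\tau$, the two leaves of value 1 share a track. Every other vertex has degree at most 4.

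### 4.5 Proof of Proposition 5

Let $H$ be a thread of $G$.

**Step 1: the head is not a socket.** Give each socket $J$ capacity 2 and every other socket capacity 1. This bounds the number of unforced edges of $H$ at the socket. A *core* consists of the three triangle vertices of a driver and the six inner vertices of its release track. Every unforced edge lies within a core or joins a socket to a plug or core vertex.

A driver adds four plugs, one core and capacity six. A gadget adds eight plugs net and capacity eight. So (3) gives
$$\#\text{plugs}+2\,\#\text{cores}=\text{total capacity}+1. \tag{10}$$

The unforced degrees in $H$ of the vertices of a core sum to 11 if it contains the head, and to 12 otherwise. So a core without the head sends an even number of unforced edges to sockets. This number is not zero, since otherwise $H$ would contain the cycle $v\,v'\ell'\ell\,w$.

If the head were a socket, every plug would send one unforced edge to a socket and every core at least two. This contradicts (10).

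**Step 2: projection to a move.** Along a track, used and unused edges alternate, except at the head. A track with no head in its interior is therefore *on* (an edge is used at each end) or *off* (none is).

If the head is in the interior, an edge is used at exactly one end. The track is on from that end to the head, and off beyond it. For a control track, this is the end at $\Phi$, by Step 1.

In a selector, the sockets need five edges from six plugs. Hence there is a unique $j$ for which $p_j$ uses its port edge, or $p_j$ is the head, or $t_j$ is the head. Call $j$ the position of the switch. For $i\ne j$, the plug $t_i$ uses $J$ and $p_i$ uses $Q_i$.

Let $P$ consist of the edges of $G_1$ used by $H$, where an edge with a track counts only if the whole track is on. Define $e$ as follows.

- If the head is $p_j$ or $t_j$, let $e$ be port $j$.
- If the head is inside a track, let $e$ be the edge of $G_1$ represented by the used end edge.
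- If the head is a vertex of $G_1$, let $e$ be the edge corresponding to the rotation under consideration.

Then $P$ is a pattern and $(P,e)$ is a move, with the same switch positions.

**Step 3: the move is legal.** Consider a gadget in which the head is none of $u_0,u_1,z_1,\dots,z_4$. Its own part of each track is on or off. Put $b=1$ if its control part is on, and $b=0$ otherwise. Call it released if it has a release part and that part is off. Following the used edges gives:

- If it is unreleased, $t_2$ is joined through $F$ and $u_b$ to $t_b$. Also $t_{1-b}$ is joined through $u_{1-b}$ to $F'$.
- If it is released, $t_0$ is joined through $z_1,\ell,\ell',z_2$ to $t_1$. Also $t_2$ is joined through $F$, $u_b$ and $u_{1-b}$ to $F'$.

In both cases the vertex $t_i$ of the closed port is joined to $F'$, and the other two are joined to each other. If the position $j$ were the closed port, those other two would form a cycle with $J$. So $j$ is not closed.

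This applies to every non-exempt switch, with the control bit and release status read in $P$. Hence $(P,e)$ is legal.

If in addition $t_j$ is not the head, then $H$ *traverses* the gadget by a path from $Q_2$ to $F'$. The only vertices of the gadget missing from this path are:

- the path from $p_j$ to $p_0$, which replaces $\sigma$ in $P$;
- the pair $E,k$, if the control part is on;
- the pair $\ell,\ell'$, if the release part is on.

These pairs lie along the corresponding edge of $P+e$. All gadgets are traversed, except possibly one that contains the head. So $H$ enters every gadget up to and including that one by the forced edge at $Q_2$.

**Step 4: every rotation is safe.** The sockets $J$ and the triangle vertices have no forced edges. Four kinds of pivot remain.

*The pivot is a socket of $G_1$.* The head is then a vertex of $G_1$, a plug $p_j$, or a plug $k$. All gadgets are traversed. By Step 3, $P$ is a thread, and it enters the pivot by its forced edge exactly when $H$ does. Apply Lemma 6(c).

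*The pivot is $Q_j$.* The head is $p_j$ or $t_j$. The thread follows $Q_2\,p_2\,Q_1\,p_1\,Q_0$ at least as far as $Q_j$, so it enters $Q_j$ by its forced edge.

*The pivot is $E$, $F$ or $F'$.* Then $e$ lies in the control set of this switch. By Lemma 6(a), the switch is idle and the track is not wholly on. Idleness gives two facts:

(i) The thread enters $F$ by its forced edge before meeting any other vertex of (8).

(ii) It contains a path $W$ from $u_0$ to $u_1$ that begins and ends with forced edges and avoids the other vertices of (8).

Indeed, if the switch is unreleased and at its stem, the gadget begins $Q_2\,t_2\,F$, and $W$ passes through $t_0,J,t_1$. If it is released and at port $j$, the thread runs $Q_j\,t_j\cdots t_{1-j}\,J\,t_2\,F$, and $W=u_0z_3z_4u_1$.

From $F$ onward, the thread therefore has one of four forms. Here $S$ is the rest of the thread, written so that it begins at the forced neighbour of $F'$.

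| Head | Thread from $F$ onward | Possible pivots in (8) |
|---|---|---|
| just before $E$ on the track | $F\,k\,E\,W\,F'\,S$ | $E$ |
| $u_0$ | $F\,k\,E\,\overline S\,F'\,\overline W$ | $E,\ F'$ |
| $u_1$ | $F\,k\,E\,\overline S\,F'\,W$ | $F',\ F$ |
| $k$ | $F\,\overline W\,F'\,S\,E\,k$ | $F$ |

Every listed pivot is entered by its forced edge.

*The pivot is an inner vertex of a release track.* Then $e=g_r$, and Lemma 6(b) applies.

If $b=0$, the position is 0 and the track is entered from $v'$. The thread runs $Q_0\,t_0\,z_1$ and contains the path $W=z_2\,t_1\,J\,t_2\,F\,k\,E\,u_0\,z_3$. So (i), (ii) and the table hold after the substitution
$$(E,u_0,F',u_1,F,k)\mapsto(\ell',z_2,z_4,z_3,z_1,\ell).$$

If $b=1$, the position is 1 and the track is entered from $w$. The thread runs $Q_1\,t_1\,z_2$ and contains $W=z_1\,t_0\,J\,t_2\,F\,u_1\,z_4$. The same argument holds after the substitution
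$$(E,u_0,F',u_1,F,k)\mapsto(\ell,z_1,z_3,z_4,z_2,\ell').$$

This proves part 1 of the proposition.

**Step 5: heads of even degree.** By Step 1, a head is a plug or a core vertex. All of these have degree 3, except the plugs $p_j$ of dangling ports, which have degree 2. A thread with such a head projects to a legal move with $e$ dangling. This move determines every track and selector, and hence the thread.

Conversely, take a legal move with $e$ dangling, and set the tracks and selectors accordingly. No switch is exempt. By the description in Step 3, every gadget gives a path from $Q_2$ to $F'$, and its remaining vertices are inserted into $P$. By Lemma 6(d), $P$ is a thread, so the result is a thread of $G$.

Lemma 6(d) now gives the bijection with $\operatorname{Fix}(f)$. This proves Proposition 5 and Theorem 2. ∎

## References

1. N. Alon, Combinatorial Nullstellensatz, *Combin. Probab. Comput.* 8 (1999), 7–29.
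2. P. Beame, S. Cook, J. Edmonds, R. Impagliazzo and T. Pitassi, The relative complexity of NP search problems, *J. Comput. System Sci.* 57 (1998), 3–19.
3. A. Belovs, G. Ivanyos, Y. Qiao, M. Santha and S. Yang, On the polynomial parity argument complexity of the Combinatorial Nullstellensatz, CCC 2017; arXiv:1710.08602.
4. C. H. Bennett, Logical reversibility of computation, *IBM J. Res. Develop.* 17 (1973), 525–532.
5. A. Björklund, The arithmetic circuit Combinatorial Nullstellensatz is NP-hard, arXiv:2606.08646.
6. A. Björklund, P. Kaski and J. Nederlof, Another Hamiltonian cycle in bipartite Pfaffian graphs, ICALP 2024; arXiv:2308.01574.
7. K. Cameron, Thomason's algorithm for finding a second hamiltonian circuit through a given edge in a cubic graph is exponential on Krawczyk's graphs, *Discrete Math.* 235 (2001), 69–77.
8. A. Deligkas, G. B. Mertzios, P. G. Spirakis and V. Zamaraev, Exact and approximate algorithms for computing a second Hamiltonian cycle, arXiv:2004.06036.
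9. J. A. De Loera, C. Hillar, P. N. Malkin and M. Omar, Recognizing graph theoretic properties with polynomial ideals, arXiv:1002.4435.
10. D. Eppstein, The complexity of iterated reversible computation, arXiv:2112.11607.
11. M. Göös, P. Kamath, K. Sotiraki and M. Zampetakis, On the complexity of modulo-$q$ arguments and the Chevalley–Warning theorem, CCC 2020; arXiv:1912.04467.
12. A. Krawczyk, The complexity of finding a second Hamiltonian cycle in cubic graphs, *J. Comput. System Sci.* 58 (1999), 641–647.
13. C. H. Papadimitriou, On the complexity of the parity argument and other inefficient proofs of existence, *J. Comput. System Sci.* 48 (1994), 498–532.
14. A. G. Thomason, Hamiltonian cycles and uniquely edge colourable graphs, *Ann. Discrete Math.* 3 (1978), 259–268.
15. W. T. Tutte, On Hamiltonian circuits, *J. London Math. Soc.* 21 (1946), 98–101.
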